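# Error Distributions That Permit Fixed-T Inference in Binary Choice Panel Models, with a Complete Solution for Three Periods

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper determines the error distributions for which the slope of a binary choice panel model with unrestricted fixed effects has a nonzero information bound at a fixed panel length. With two periods, only the logistic distribution qualifies (Chamberlain, 2010). Davezies, D'Haultfœuille and Mugnier (2023) obtain a larger family for longer panels and leave open whether it is exhaustive. We show that it is not, and we describe the whole class among real analytic distribution functions. The information bound is nonzero at some panel length if and only if the distribution function is quasi-abelian, that is, a rational function on a commutative algebraic group evaluated along a one-parameter subgroup. In that case the slope is also point identified in a sufficiently long panel. With three periods, the admissible distribution functions are exactly the ratios of two solutions of a third-order linear differential equation with constant coefficients. Every finite mixture of logistic distributions belongs to the class, whereas finite normal mixtures and the Student and extreme value distributions do not.

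## 1 Introduction

Binary choice models with individual effects are a standard tool for studying participation, entry and other discrete decisions in panel data. When the effects may depend arbitrarily on the covariates, the model is a mixture with an unrestricted mixing distribution. Since Rasch (1960) and Andersen (1970), it has been known that logistic errors allow these effects to be eliminated exactly.

A basic question is which other error distributions allow this. Chamberlain (2010) proves that, with two periods, the information bound for the slope is zero for every other distribution. Johnson (2004) and Davezies, D'Haultfœuille and Mugnier (2023) show that longer panels behave differently. They obtain moment restrictions when the odds $F/(1-F)$, or their reciprocal, form a finite sum of exponentials. The latter authors leave open whether point identification is possible for any other distribution. To our knowledge, no characterization has been available for any panel length beyond two.

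This paper answers the question for real analytic $F$. In a related setting, Hao and Kasahara (2025) observe that, under conditional independence over time, the degeneracy of a mixture is governed by products of terms from different periods. In their normal mixture model, such products remove a linear dependence that is present in a cross-section (their Proposition 2). We use cross-period products in two ways. Their linear dependence decides whether the fixed effect can be eliminated at all. When it can, a product across two blocks of periods turns a term that might cancel in the mixture into a square, which cannot.

We make three contributions. First, we show that exact moment restrictions exist at all covariate values, for some panel length, if and only if $F$ is quasi-abelian. This class contains all ratios of exponential polynomials, and also functions built from elliptic functions.

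Second, we solve the three-period case. The solutions strictly contain the two known families and join them into one.

Third, we establish the statistical consequences. If $T_0$ is the first panel length at which moment restrictions exist, then the information bound is zero for $T<T_0$ and can be nonsingular at $T=T_0$. For $T\ge 2T_0$, under a support and continuity condition, the bound is nonsingular and the slope is point identified, including its scale.

Several ingredients come from earlier work. The link between linear independence of choice probabilities and lack of information is due to Chamberlain (2010) and is developed generally by Bonhomme (2012). Section 5 adapts their argument. Dimension counts for moment restrictions are familiar from dynamic logit models (Honoré and Weidner, 2020; Dano, 2023). We also use the sign argument of Manski (1987), and Vandermeulen and Scott (2019) likewise obtain squares from repeated observations. The passage from an addition formula to a group goes back to Weierstrass and Painlevé (1903), and we rely on a theorem of Weil (1955). Shulman (2013) discusses related functional equations. The lack of exact restrictions in the probit model is not claimed as new; see Dhaene and Weidner (2023) for approximate ones.

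Section 2 presents the model. Section 3 gives the characterization, and Section 4 treats three periods. Sections 5 and 6 study identification and information below and above $T_0$. Section 7 considers piecewise analytic distributions, and Section 8 concludes. Proofs are in the Appendix.

We write $:=$ for a definition and use "almost every" for Lebesgue measure. A polynomial is *multi-affine* if its degree in each variable is at most one. Capital letters $X$ and $Y$ denote random variables, and $x$ and $y$ denote their values.

## 2 Binary choice panel model with fixed effects

Consider the model

$$Y_t=\mathbb 1\{\varepsilon_t\le X_t^\top\beta+\alpha\},\qquad t=1,\dots,T,$$

where $\beta\in\mathbb R^q$ and $X$ is the $T\times q$ matrix with rows $X_t^\top$. The errors are i.i.d. with known distribution function $F$ and are independent of $(X,\alpha)$. The conditional distribution $H(\cdot\mid x)$ of $\alpha$ is unknown.

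**Assumption 1.** (a) $F$ is real analytic on $\mathbb R$. (b) $F'^2\le CF(1-F)$ for some constant $C$.

**Assumption 2.** $\beta\neq0$, $X$ has a Lebesgue density and finite second moments, and $H(\cdot\mid x)$ has support $\mathbb R$ for every $x$.

Assumption 1(a) makes $F$ strictly increasing. Assumption 1(b) holds whenever $F''$ is bounded, and it implies that $F'$ is bounded.

For $u\in\mathbb R$ and $v\in\mathbb R^T$, let $p(u,v)$ be the vector with entries

$$p_y(u,v):=\prod_{t=1}^TF(u+v_t)^{y_t}\{1-F(u+v_t)\}^{1-y_t},\qquad y\in\{0,1\}^T.$$

The conditional choice probabilities are $\pi(x;\beta,H):=\int p(u,x\beta)\,H(du\mid x)$. We call $\beta$ *identified* if no pair $(b,H')$ with $b\ne\beta$ gives the same probabilities almost surely. No restriction is placed on $H'$.

To define the information bound, let $d\in\mathbb R^q$, and let $h(u,x)$ be bounded and measurable with $\int h\,dH(\cdot\mid x)=0$. Put

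$$\dot\pi_d(x):=\int\nabla_vp(u,x\beta)\,xd\;H(du\mid x),\qquad \pi_h(x):=\int h(u,x)\,p(u,x\beta)\,H(du\mid x).$$

These are the derivatives of $\pi$ when $\beta$ moves in direction $d$ and when $H$ moves along $(1+\eta h)H$. The efficient information matrix $\mathcal I$ is given by

$$d^\top\mathcal Id:=\inf_h\ \mathbb E\sum_y\frac{\{\dot\pi_{d,y}(X)-\pi_{h,y}(X)\}^2}{\pi_y(X;\beta,H)}.$$

Define

$$\mathcal V(v):=\operatorname{span}\{p(u,v):u\in\mathbb R\},\qquad \mathcal N(v):=\mathcal V(v)^\perp .$$

An element $m\in\mathcal N(x\beta)$ is a function of the outcomes with $\mathbb E[m(Y)\mid X=x,\alpha]=0$ for every $\alpha$. It is therefore a moment restriction free of the fixed effect.

Every function on $\{0,1\}^T$ extends uniquely to a multi-affine polynomial, and

$$m^\top p(u,v)=m\big(F(u+v_1),\dots,F(u+v_T)\big).$$

Hence $\mathcal N(v)\ne\{0\}$ exactly when the $2^T$ cross-period products

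$$u\mapsto\prod_{t\in S}F(u+v_t),\qquad S\subseteq\{1,\dots,T\},\tag{1}$$

are linearly dependent. Let $T_0=T_0(F)$ be the least $T$ for which this happens at every $v\in\mathbb R^T$, with $T_0=\infty$ if there is none. Always $T_0\ge2$, and the logit has $T_0=2$.

## 3 Linear dependence among cross-period products

We call a meromorphic function $f$ on $\mathbb C$ *quasi-abelian* if $f=R\circ\gamma$, where

- $G$ is a connected commutative complex algebraic group,
- $\gamma:\mathbb C\to G$ is a holomorphic homomorphism with Zariski dense image, and
- $R$ is a rational function on $G$.

The additive group gives $u$, the multiplicative group gives $e^{\lambda u}$, and elliptic curves give the elliptic functions. Taking the Zariski closure of $(\gamma_1,\gamma_2)$ in a product of two groups shows that quasi-abelian functions form a field. If $G$ is a linear group, $f$ is a ratio of exponential polynomials.

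**Proposition 1.** *Under Assumption 1(a), the following are equivalent.*

*(a) $T_0<\infty$.*

*(b) $F$ extends meromorphically to $\mathbb C$, and there is a finite-dimensional space $L$ of meromorphic functions such that $F(\cdot+s)$ is a ratio of two elements of $L$ for all real $s$ outside a countable set.*

*(c) $F$ is the restriction of a quasi-abelian function.*

*When (b) holds, $T_0\le\dim L$.*

The characterization yields two conditions that are easy to check.

**Corollary 1.** *If Assumption 1(a) holds and $T_0<\infty$, then $F$ extends meromorphically to $\mathbb C$. Moreover, there are $c,C>0$ such that $\min\{F(-u),1-F(u)\}\ge ce^{-Cu}$ for all $u\ge0$.*

**Example 1 (Distributions with $T_0=\infty$).** The tail condition excludes the normal distribution, every finite normal mixture, and the extreme value distribution. The first condition excludes the Student, Cauchy and hyperbolic secant distributions, because their densities have branch points or poles with nonzero residue.

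**Example 2 (Logistic mixtures).** Every finite mixture of logistic distributions is a ratio of exponential polynomials, so $T_0<\infty$. With $J$ components and a common scale, $F$ is a rational function of degree at most $J$ in $z=e^{\lambda u}$. After clearing denominators, the products (1) are polynomials in $z$ of degree at most $JT$. Hence $T_0\le T$ whenever $2^T>JT+1$. For instance, $T_0\le6$ for mixtures with up to ten components.

**Example 3 (An elliptic solution).** Let $F/(1-F)=e^{\lambda u}\operatorname{dn}(u)$, where $\operatorname{dn}$ is Jacobi's elliptic function and $\lambda>\max_{\mathbb R}|\operatorname{dn}'/\operatorname{dn}|$. For four distinct indices, the six products $\operatorname{dn}(u+v_s)\operatorname{dn}(u+v_t)$ are elliptic functions with at most simple poles at four points of a common period cell. Such functions form a four-dimensional space. The six probabilities $p_y$ with $\sum_ty_t=2$ are therefore dependent, and $T_0\le4$. This $F$ is not a ratio of exponential polynomials, because its odds have a two-dimensional lattice of poles.

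## 4 The case of three periods

The next proposition is the three-period counterpart of Chamberlain's characterization of the logit.

**Proposition 2.** *Under Assumption 1(a), $T_0\le3$ if and only if $F=P/Q$, where $P$ and $Q$ solve a common third-order homogeneous linear differential equation with constant, possibly complex, coefficients.*

For example, characteristic roots $0<\lambda_1<\lambda_2$ give the distribution functions with

$$\frac{F(u)}{1-F(u)}=\frac{a\,e^{\lambda_1u}+b\,e^{\lambda_2u}}{1+c\,e^{\lambda_1u}}.\tag{2}$$

The two three-period families of Davezies, D'Haultfœuille and Mugnier (2023) are the cases $c=0$ and $a=0$.

A mixture of two logistic distributions with unit scale and different locations has the form (2) with $(\lambda_1,\lambda_2)=(1,2)$. Its odds have both zeros and poles in $\mathbb C$. It thus lies outside their families for every $T$, since there either the odds or their reciprocal is entire.

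A moment function for (2) is the determinant of the $3\times3$ matrix with rows

$$\Big(-y_t,\ \ \{a(1-y_t)-cy_t\}e^{\lambda_1v_t},\ \ b(1-y_t)e^{\lambda_2v_t}\Big),\qquad t=1,2,3.$$

Given $\alpha$, the rows are independent and each has mean orthogonal to $(1,e^{\lambda_1\alpha},e^{\lambda_2\alpha})$. The determinant therefore has conditional mean zero.

## 5 The failure of identification when $T<T_0$

**Proposition 3.** *Let Assumption 1 hold and $T<T_0$. Then $\{v:\mathcal N(v)\neq\{0\}\}$ is a closed null set, and the following hold.*

*(a) Under Assumption 2, $\mathcal I=0$.*

*(b) Suppose that $X$ has compact support on which $\mathcal N(x\beta)=\{0\}$. Suppose also that $H(\cdot\mid x)$ has support $\mathbb R$ and is weakly continuous in $x$. Then every $b$ sufficiently close to $\beta$ is observationally equivalent to $\beta$.*

Part (b) does not require $X$ to have a density. It covers Chamberlain's design, in which there are period dummies and the other covariates are bounded. It suffices that the period effects avoid the null set and that the other coefficients are small.

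## 6 Identification and information when $T\ge T_0$

Moment restrictions alone do not guarantee identification. They might hold at a wrong value of $\beta$ for every $\alpha$, or their violations might cancel when integrated against $H$. We exclude the first possibility by an analytic argument, and the second by using additional periods.

**Assumption 3.** There is a nonempty open set $\mathcal X\subset\mathbb R^q$ such that, on $\mathcal X^T$, the density of $X$ is positive and $H(\cdot\mid x)$ is weakly continuous in $x$.

**Proposition 4.** *Let Assumptions 1 and 2 hold and $T_0<\infty$.*

*(a) If $T\ge T_0$ and $\alpha\sim N(\mu,1)$ independently of $X$, then $\mathcal I$ is nonsingular for all but countably many $\mu$.*

*(b) If $T\ge2T_0$ and Assumption 3 holds, then $\beta$ is identified and $\mathcal I$ is nonsingular.*

*(c) Suppose that $F$ is a ratio of two elements of $L=\operatorname{span}_{\mathbb R}\{u^je^{\lambda_iu}:0\le j<r_i\}$, where the $\lambda_i$ are real and $r:=\dim L<\infty$. If $T\ge T_0+\binom{2T_0+r-1}{r-1}$, then the conclusion of (b) holds without Assumption 3.*

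Together with Proposition 3(a), part (a) shows that $T_0$ is the exact threshold for positive information. Part (c) applies to every finite logistic mixture. Propositions 1, 3 and 4 give the following dichotomy.

**Corollary 2.** *Let Assumptions 1–3 hold. If $F$ is not quasi-abelian, then $\mathcal I=0$, however large $T$ is. If $F$ is quasi-abelian, then $T_0<\infty$, and $\beta$ is identified with nonsingular information whenever $T\ge2T_0$.*

## 7 Piecewise analytic error distributions

Without analyticity, further solutions arise by gluing.

**Proposition 5.** *Let $F$ be continuous and real analytic outside a finite set. Then $T_0<\infty$ if and only if each analytic piece of $F$ is the restriction of a quasi-abelian function.*

**Example 4 (Laplace errors).** Let $F'(u)=e^{-|u|}/2$ and $v_1\le v_2\le v_3\le v_4$. Then

$$m(y)=\big(e^{v_2}y_1-e^{v_1}y_2\big)\big\{e^{v_3}(1-y_3)-e^{v_4}(1-y_4)\big\}$$

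belongs to $\mathcal N(v)$. The first factor has conditional mean zero if $\alpha+v_2\le0$, and the second has conditional mean zero otherwise.

## 8 Conclusion

Among real analytic error distributions, a fixed-effects binary choice model has positive information at some fixed panel length exactly when its distribution function is quasi-abelian. With three periods, the class consists of ratios of solutions of a third-order linear equation. Finite logistic mixtures, which can approximate any density, all admit exact moment restrictions.

Some questions remain. We do not list the solutions separately for each $T\ge4$, and we do not treat distribution functions that are not piecewise analytic. For piecewise analytic ones we characterize only the existence of moment restrictions. We also do not know whether Assumption 3 can be dropped outside the class in Proposition 4(c). The construction of efficient estimators is left for future work.

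## A Appendix

### A.1 Proof of Propositions

The proofs use Lemmas 1–4 of Section A.2, which do not depend on the propositions. We call $v$ *regular* if $\dim\mathcal V(v)$ takes its maximal value over vectors of the same length. For continuous $F$, the set of $v$ with $\mathcal N(v)\neq\{0\}$ is closed, because it is defined by the vanishing of continuous determinants.

**Proof of Proposition 1.** Lemma 2 shows that (a) implies (c).

Assume (c). Every rational function on $G\times G$ is a ratio of finite sums of products, so

$$R(gh)=\frac{\sum_ia_i(h)e_i(g)}{\sum_ib_i(h)e_i(g)},$$

with linearly independent $e_i$ and with the $b_i$ not all zero. By Zariski density we may substitute $g=\gamma(u)$ and $h=\gamma(s)$. For $s$ outside a discrete set, the coefficients are finite and the denominator is not identically zero in $u$. Thus (b) holds with $L:=\operatorname{span}\{e_i\circ\gamma\}$.

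Assume (b), and let the vector $g$ list a basis of $L$, with $r:=\dim L$. Take $v\in\mathbb R^r$ with no exceptional coordinate, and write $F(\cdot+v_t)=a_t^\top g/b_t^\top g$ with $a_t,b_t\in\mathbb C^r$. Substitute $z_t=F(\cdot+v_t)$ in the vectors $a_t-z_tb_t$. This gives $r$ vectors over the field of meromorphic functions. All are orthogonal to $g$, so they are linearly dependent.

Let $j$ be the least index such that the first $j$ of them are dependent. Since $b_j^\top g\neq0$, the first $j-1$ vectors together with $b_j$ are independent, so one of their $j\times j$ minors is nonzero. The corresponding minor of $(a_t-z_tb_t)_{t\le j}$ is a multi-affine polynomial in $z$ with a nonzero coefficient of $z_j$, and it vanishes after the substitution. Its real or imaginary part is a nonzero element of $\mathcal N(v)$. Such $v$ are dense, so $T_0\le r$. ∎

**Proof of Corollary 1.** Take $L$ as in Proposition 1(b), multiplied by a polynomial so that its elements have no poles on $[-2,2]$. By compactness and analyticity, there is $c>0$ with the following property. If $P,Q\in L$ have supremum norm one on $[-2,2]$, then each of $[-2,-1]$ and $[1,2]$ contains a point where $|PQ|\ge c$. At such a point, $c\le|P/Q|\le1/c$.

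For nonexceptional $s$, write $F(\cdot+s)=\kappa P/Q$ with $\kappa>0$ and $P,Q$ so normalized. Monotonicity gives $F(s+1)\le\kappa/c$ and $F(s-1)\ge\kappa c$. Hence $F(s-1)\ge c^2F(s+1)$, and this holds for all $s$ by continuity. Iteration bounds the left tail. The same argument applied to $1-F$ bounds the right tail. ∎

**Proof of Proposition 2.** Sufficiency follows from Proposition 1, with $L$ the solution space of the equation. We prove necessity in four steps. Write $F_s:=F(\cdot+s)$. Call two spaces of meromorphic functions *proportional* if one is a nonzero meromorphic multiple of the other.

*Step 1: reduction.* It suffices to find a space $L$ of dimension at most three that is proportional to all its real translates and in which $F$ is a ratio.

To see this, work on a small disc and multiply $L$ by a function that makes the Wronskian of a basis equal to one. A small translate of $L$ then equals $\lambda L$ for some function $\lambda$. Comparing Wronskians shows that $\lambda^{\dim L}$ is constant, so $\lambda$ is constant. Thus $L$ is invariant under small translations, and hence under differentiation. The Cayley–Hamilton theorem gives the differential equation, and the representation of $F$ extends by analyticity.

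If $T_0=2$, Lemma 2(b) shows that the translates of $F$ are Möbius functions of one another, so $L=\operatorname{span}\{1,F\}$ works. Assume from now on that $T_0=3$.

*Step 2: base points.* Almost every pair $(w_1,w_2)$ is free in the sense of Lemma 2. Fix one and put $f_i:=F_{w_i}$. By Lemma 2(b), the field $K_0$ generated by all translates of $F$ equals $\mathbb C(f_1,f_2)$, and the same holds for every free pair. Also,

$$F_s=A_s(f_1,f_2)/B_s(f_1,f_2),$$

where $A_s$ and $B_s$ are forms of bidegree $(1,1)$ on $\mathbb P^1\times\mathbb P^1$ with coefficients meromorphic in $s$.

For almost every real $s$, both $(w_1,s)$ and $(w_2,s)$ are free. Then $F_s$ is not a Möbius function of $f_1$ or of $f_2$, so $A_s$ and $B_s$ are coprime. Their common zero scheme $Z_s$ has length two.

*Step 3: a fixed base point.* Suppose first that $f_1$ and $f_2$ are algebraically independent. For almost every $(s,s')$, the functions $F_s,F_{s'}$ generate $K_0$, so they define a birational self-map of $\mathbb P^1\times\mathbb P^1$. If $Z_s$ and $Z_{s'}$ were disjoint, this map would have degree two, which is the intersection number of two $(1,1)$-curves. Hence they meet. Fixing $s'$, we find a point $\zeta$ that lies in $Z_s$ for uncountably many $s$.

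Suppose instead that $K_0$ is the function field of a smooth projective curve $C$. Translations induce automorphisms of $K_0$, so all $F_s$ have the same degree $e$ on $C$. The pair $(f_1,f_2)$ maps $C$ birationally onto a curve $\bar C$ of bidegree $(e,e)$, and the genus of $C$ is at most $(e-1)^2$.

- If $e\le2$ and the genus is zero, then $K_0=\mathbb C(z)$ and translations act on $z$ by Möbius maps. Step 1 applies with $L=\operatorname{span}\{1,z,z^2\}$.
- The genus cannot be one. The inclusion of $K_0$ in the meromorphic functions gives a holomorphic map $\xi:\mathbb C\to C$ with $\xi(u+1)=\sigma(\xi(u))$ for an automorphism $\sigma$. On a complex torus $\sigma$ is an isometry, so $\xi(n_j)\to\xi(0)$ along some integers $n_j\to\infty$. Then $F(n_j)\to F(0)<1$, which is impossible.
- If $e\ge3$, then $A_s$ and $B_s$ each have $2e$ zeros on $C$, while their ratio has degree $e$. They therefore share $e$ zeros, counted with multiplicity. If $Z_s$ avoided the singular points of $\bar C$, they would share at most two. Hence some singular point $\zeta$ lies in $Z_s$ for uncountably many $s$.

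In both remaining cases, $A_s(\zeta)=B_s(\zeta)=0$ identically in $s$, by meromorphy. The forms vanishing at $\zeta$, evaluated at $(f_1,f_2)$, give a three-dimensional space in which almost every $F_s$ is a ratio. Call any three-dimensional space with this property a *net*.

*Step 4: invariance.* We claim that there are at most two nets up to proportionality. Given three nets, choose $w_1,w_2,s$ pairwise free and such that $f_1,f_2,F_s$ are ratios in each of them.

In a given net, the numerator and denominator of $f_i$ span a plane. The two planes are distinct because the pair is free, so they span the net and meet in a line. Dividing by a generator of that line turns the net into $\operatorname{span}\{1,\phi_1,\phi_2\}$, where $\phi_i$ is a Möbius function of $f_i$. Clearing denominators shows that the net is proportional to the space of $(1,1)$-forms vanishing at a single point. Hence $F_s$ is a ratio of two forms vanishing at that point.

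The representation of $F_s$ by $(1,1)$-forms is unique up to a scalar. Indeed, two representations give a $(2,2)$-form that vanishes at $(f_1,f_2)$. In the remaining cases this form must be zero, and coprimality gives uniqueness. The point attached to each net therefore lies in $Z_s$, which has at most two points. This proves the claim.

Real translations act on the set of classes of nets. The action is trivial, because this set has at most two elements and every translation is the square of another. Step 1 now applies. ∎

**Proof of Proposition 3.** Since $T<T_0$, some $v$ has $\mathcal N(v)=\{0\}$. By Lemma 1, this holds outside a closed null set. Under Assumption 2, $X\beta$ has a density, so (a) follows from Lemma 3.

For (b), put $\Gamma_b(x):=\int p(u,xb)p(u,xb)^\top H(du\mid x)$. This matrix is jointly continuous in $(b,x)$ and is positive definite at $b=\beta$ on the support of $X$. By compactness, its inverse is uniformly bounded for $b$ near $\beta$. Define

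$$h_b(u,x):=p(u,xb)^\top\Gamma_b(x)^{-1}\{\pi(x;\beta,H)-\pi(x;b,H)\}.$$

Then $h_b\to0$ uniformly as $b\to\beta$, and

$$\int h_b(u,x)\,p(u,xb)\,H(du\mid x)=\pi(x;\beta,H)-\pi(x;b,H).$$

Summing the entries gives $\int h_b\,dH=0$. For $b$ near $\beta$, therefore, $H':=(1+h_b)H$ is a probability kernel and $\pi(x;b,H')=\pi(x;\beta,H)$. ∎

**Proof of Proposition 4.** Let $x^1$ and $Y^1$ refer to the first $T_0$ periods. If $m\in\mathcal N(x^1b)$, conditional independence shows that $m(Y^1)$, multiplied by any function of the remaining outcomes, belongs to $\mathcal N(xb)$.

Suppose that $b$ is observationally equivalent to $\beta$. The sign of $\mathbb E[Y_1-Y_2\mid X]$ then equals both the sign of $(X_1-X_2)^\top\beta$ and the sign of $(X_1-X_2)^\top b$. Hence $b$ is not a nonpositive multiple of $\beta$, and Lemma 4(a) applies if $b\neq\beta$.

*Part (a).* Choose $x^0$ in the support of $X^1$ such that $v^0:=x^0\beta$ is regular and Lemma 4(b) holds with $d=\beta$. Let $m$ and $\phi$ be as in that lemma. Let $m_v$ be the projection of $m$ on $\mathcal N(v)$, and define the row vector

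$$c(v):=\int m_v^\top\nabla_vp(u,v)\,H(du).$$

It is continuous near $v^0$. The number $c(v^0)v^0$ is the Gaussian convolution of the bounded nonzero function $\phi$, evaluated at $\mu$. It is thus a nonzero analytic function of $\mu$ and has countably many zeros.

For any other $\mu$, we have $c(v)v\neq0$ near $v^0$. If $d$ is a nonzero multiple of $\beta$, this gives $c(x^1\beta)x^1d\ne0$ near $x^0$. If $d$ is linearly independent of $\beta$, the same holds almost surely near $x^0$, because $(X^1\beta,X^1d)$ has a density. In either case $\dot\pi_d(X)\notin\mathcal V(X\beta)$ with positive probability, and Lemma 3 applies.

*Part (b).* Let $x^2$ and $Y^2$ refer to the next $T_0$ periods, and fix the covariates of any later periods in $\mathcal X$.

Suppose that $(b,H')$ is observationally equivalent to $(\beta,H)$ with $b\ne\beta$. Choose $x^0\in\mathcal X^{T_0}$ such that $x^0b$ is regular and Lemma 4(a) supplies $m$ and $\phi$. Let $m_{x^1}$ be the projection of $m$ on $\mathcal N(x^1b)$. The statistic $m_{X^1}(Y^1)\,m(Y^2)$ has conditional mean zero under $(b,H')$. Under $(\beta,H)$, its conditional mean is

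$$\int m_{x^1}^\top p(u,x^1\beta)\;m^\top p(u,x^2\beta)\,H(du\mid x).$$

At $x^1=x^2=x^0$ this equals $\int\phi^2\,dH>0$. It is continuous there by Assumption 3, so it is positive on a set of positive probability. This contradiction proves identification.

Now let $d\ne0$. Choose $x^0\in\mathcal X^{T_0}$ such that $x^0\beta$ is regular and Lemma 4(b) supplies $m$ and $\phi$. Let $m_{x^1}$ be the projection of $m$ on $\mathcal N(x^1\beta)$. The function $m_{x^1}(Y^1)\,m(Y^2)$ lies in $\mathcal N(x\beta)$. Since $m_{x^1}^\top p(u,x^1\beta)=0$, the product rule shows that its inner product with $\dot\pi_d(x)$ is

$$\int\big\{m_{x^1}^\top\nabla_vp(u,x^1\beta)\,x^1d\big\}\;m^\top p(u,x^2\beta)\,H(du\mid x).\tag{3}$$

Take $x^1=x^0$ and $x^2=x^0+\eta\,x^0d\,\beta^\top/\|\beta\|^2$, so that $x^2\beta=x^0\beta+\eta\,x^0d$. As $\eta\to0$, the function $\eta^{-1}m^\top p(\cdot,x^2\beta)$ converges to $\phi$ boundedly and locally uniformly. Hence (3), divided by $\eta$, tends to $\int\phi^2\,dH>0$. Thus (3) is nonzero at some point of $\mathcal X^T$, and by continuity on an open set. Lemma 3 gives $d^\top\mathcal Id>0$.

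*Part (c).* Write $F=P/Q$ with $P,Q\in L$. For almost every $x$, take $m$ and $\phi$ from either part of Lemma 4, and put $v:=x\beta$. The function $\phi(u)\prod_{t\le T_0}Q(u+v_t)^2$ lies in the span of products of $2T_0$ elements of $L$. This span is closed under differentiation, has real exponents, and has dimension at most $\binom{2T_0+r-1}{r-1}$. A nonzero element of such a space has fewer real zeros than the dimension (Pólya and Szegő, 1976, Part V, Problem 75).

Let $u_1,\dots,u_n$ be the points where $\phi$ changes sign. By the bound on $T$, we may define

$$\psi(y):=\pm\prod_{j=1}^n\big\{y_{T_0+j}-F(u_j+v_{T_0+j})\big\}.$$

Since $F$ is strictly increasing, the sign can be chosen so that $\phi(u)\,\mathbb E[\psi(Y)\mid x,\alpha=u]$ is positive outside a finite set of $u$. Its integral against $H(\cdot\mid x)$ is therefore positive. Testing against $m\psi$ shows that $\pi(x;\beta,H)\notin\mathcal V(xb)$ in the first case, and that $\dot\pi_d(x)\notin\mathcal V(x\beta)$ in the second. These statements hold for almost every $x$. The first gives identification, and the second gives nonsingularity by Lemma 3. ∎

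**Proof of Proposition 5.** Suppose that $T_0<\infty$. For any nonconstant piece, apply Lemma 2 to $F(u_0+\cdot)$, with $u_0$ in the interior of the piece. Constant pieces are trivially quasi-abelian.

Conversely, suppose that there are $J$ breakpoints and that all pieces are quasi-abelian. As in the proof of Proposition 1, there is one space $L$, of dimension $r$, in which almost every translate of every piece is a ratio. The breakpoints of $F(\cdot+v_1),\dots,F(\cdot+v_T)$ divide the line into at most $JT+1$ intervals. On each interval, multiplying by a common denominator places the products (1) in the span of $T$-fold products of elements of $L$. For almost every $v$, the products (1) thus span a space of dimension at most $(JT+1)\binom{T+r-1}{r-1}$. This is less than $2^T$ for large $T$. Dependence extends to every $v$ by closedness. ∎

### A.2 Lemmas

**Lemma 1.** *Let $(f_i)$ be any family of real analytic maps from $\mathbb R^n$ to $\mathbb R^N$. The dimension of $\operatorname{span}_i f_i(v)$ equals its maximum on an open set with null complement, and the orthogonal projection on the span is continuous on that set. In particular, an upper bound on the dimension that holds on a set of positive measure holds everywhere.*

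*Proof.* At a point of maximal dimension, choose a nonzero minor of that size. The minor is analytic, so its zero set is closed and null. Near the chosen point, the corresponding vectors form a continuous basis of the span. ∎

**Lemma 2.** *Let $f$ be real analytic and nonconstant near $0$. Suppose that, for some $T$, the products $\prod_{t\in S}f(u+v_t)$ are linearly dependent near $u=0$ for all sufficiently small $v\in\mathbb R^T$. Let $k+1$ be the least such $T$. Call $w\in\mathbb R^k$* free *if the functions $g_S(u):=\prod_{t\in S}f(u+w_t)$, $S\subseteq\{1,\dots,k\}$, are linearly independent. Then the following hold.*

*(a) $f$ extends meromorphically to $\mathbb C$.*

*(b) For every free $w$, there are $a_S,b_S$ in the field generated by the translates of $f$, with the $b_S$ not all zero, such that*

$$f(u+s)\sum_Sb_S(s)g_S(u)=\sum_Sa_S(s)g_S(u).\tag{4}$$

*Every translate $f(\cdot+s)$, $s\in\mathbb C$, is a ratio of two linear combinations of the $g_S$.*

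*(c) $f$ is quasi-abelian.*

For $f=F$ under Assumption 1(a), Lemma 1 shows that $k+1=T_0$ and that almost every $w$ is free.

*Proof.* Consider the $2^{k+1}$ functions $g_S(u)$ and $g_S(u)f(u+s)$. They are linearly dependent in $u$ if and only if every determinant formed by evaluating them at $2^{k+1}$ points vanishes. By hypothesis, these determinants vanish for small real $(w,s)$.

(a) Let $f$ be holomorphic on $|u|<4\eta$. By minimality of $k+1$, there are arbitrarily small free $w$; choose one with $|w_t|<\eta$. By the identity theorem, the determinants vanish for complex $|s|<3\eta$. For each such $s$, therefore,

$$f(u+s)B_s(u)=A_s(u)\quad\text{on }|u|<\eta,$$

where $A_s,B_s\in\operatorname{span}\{g_S\}$. Freeness forces $B_s\not\equiv0$.

Suppose that $f$ is meromorphic on $|u|<\rho$ with $\rho\ge4\eta$. Then $A_s(\cdot-s)/B_s(\cdot-s)$ continues $f$ to the disc of radius $\rho-\eta$ about $s$. If two of these discs overlap, both contain the midpoint of their centers, and near that point both continuations equal $f$. The continuations thus glue to a meromorphic function on $|u|<\rho+2\eta$. Iterating proves (a).

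(b) The determinants are now meromorphic in all their arguments, so they vanish identically. Fix a free $w$. For each fixed $u$ that is not a pole of any $g_S$, the values of our $2^{k+1}$ functions form a row vector of functions of $s$. Its entries lie in the field generated by the translates of $f$. All maximal minors of these rows vanish, so the rows have a common nonzero null vector over that field. This gives (4). If all $b_S$ were zero, freeness would make all $a_S$ zero as well.

Given $s_0\in\mathbb C$, multiply the coefficient vector by a power of $s-s_0$ so that it is finite and nonzero at $s_0$. Evaluating (4) at $s_0$ and using freeness again gives the last assertion.

(c) Let $K$ be the field generated over $\mathbb C$ by the functions $f(c+\cdot)$ and $f(c-\cdot)$, $c\in\mathbb C$. It is invariant under translation and reflection, and it is finitely generated by (b). Let $V$ be an irreducible variety with function field $K$.

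The map $g\otimes h\mapsto g(u)h(s)$ is injective on $K\otimes_{\mathbb C}K$. It therefore identifies the function field of $V\times V$ with a field $K^{(2)}$ of meromorphic functions of $(u,s)$, and similarly for three factors.

Applying (4) at $(c+u,s)$ and at $(c-u,-s)$ shows that $g(u+s)\in K^{(2)}$ for each generator $g$ of $K$, and hence for every $g\in K$. The embedding $g\mapsto g(u+s)$ defines a dominant rational map $\mu:V\times V\dashrightarrow V$. It is commutative and associative because addition is.

The map $(x,y)\mapsto(\mu(x,y),y)$ corresponds to the substitution $(u,s)\mapsto(u+s,s)$. The inverse substitution $(u,s)\mapsto(u-s,s)$ also preserves $K^{(2)}$, by reflection invariance. So this map is birational, and by symmetry so is $(x,y)\mapsto(x,\mu(x,y))$.

We now use the theorem of Weil (1955): *if an associative rational law $\mu$ on an irreducible variety makes these two maps birational, then the variety is birational to a connected algebraic group, with $\mu$ corresponding to multiplication.* We obtain a commutative group $G$ with $\mathbb C(G)=K$.

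Take an affine open subset of $G$. Its coordinate functions, viewed as elements of $K$, are meromorphic on $\mathbb C$. Outside the discrete set $Z$ of their poles, they define a holomorphic map $\gamma$ into $G$. Every element of $K$ equals $R\circ\gamma$ for the corresponding $R\in\mathbb C(G)$. In particular, the image of $\gamma$ is Zariski dense.

By the definition of $\mu$, the identity $\gamma(u)\gamma(s)=\gamma(u+s)$ holds on a dense set of pairs. By continuity it holds whenever $u,s,u+s\notin Z$. Near any $u_0\in Z$, the formula $\gamma(u)=\gamma(u-s)\gamma(s)$, with $s$ fixed and $s,u_0-s\notin Z$, extends $\gamma$ holomorphically. The extension is a homomorphism, and $f=R\circ\gamma$ for some $R$. ∎

**Lemma 3.** *Under Assumptions 1 and 2, $d^\top\mathcal Id=0$ if and only if $\dot\pi_d(X)\in\mathcal V(X\beta)$ almost surely.*

*Proof.* By the Cauchy–Schwarz inequality and Assumption 1(b),

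$$\sum_y\frac{\dot\pi_{d,y}(x)^2}{\pi_y(x)}\le\int\sum_t\frac{(x_t^\top d)^2F'(u+x_t^\top\beta)^2}{F(u+x_t^\top\beta)\{1-F(u+x_t^\top\beta)\}}\,H(du\mid x)\le C\|xd\|^2,$$

and the right side is integrable.

Suppose that the inclusion holds. The matrix $\Gamma(x):=\int p(u,x\beta)p(u,x\beta)^\top H(du\mid x)$ has range $\mathcal V(x\beta)$, because $H(\cdot\mid x)$ has full support. With $\Gamma^+$ its pseudoinverse, put

$$h_n(u,x):=p(u,x\beta)^\top\Gamma(x)^+\dot\pi_d(x)\;\mathbb 1\{\|\Gamma(x)^+\dot\pi_d(x)\|\le n\}.$$

This function is bounded. We have $\pi_{h_n}=\dot\pi_d$ on the indicated set, and $\pi_{h_n}=0$ outside it. The entries of $\dot\pi_d$ sum to zero, so $\int h_n\,dH=0$. Dominated convergence gives $d^\top\mathcal Id=0$.

Conversely, let $m_x$ be the projection of $\dot\pi_d(x)$ on $\mathcal N(x\beta)$, scaled to unit length when it is nonzero. Then $m_x^\top\pi_h(x)=0$ for every $h$. Since $\sum_ym_x(y)^2\pi_y(x)\le1$, the Cauchy–Schwarz inequality gives

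$$d^\top\mathcal Id\ge\big(\mathbb E[m_X^\top\dot\pi_d(X)]\big)^2.$$

This is positive unless the inclusion holds almost surely. ∎

**Lemma 4.** *Let Assumption 1(a) hold, with $T=T_0<\infty$ and $\beta\ne0$.*

*(a) Suppose that $b\neq\beta$ is not a nonpositive multiple of $\beta$. For almost every $x$, there is $m\in\mathcal N(xb)$ such that $\phi(u):=m^\top p(u,x\beta)$ is not identically zero.*

*(b) Suppose that $d\ne0$. For almost every $x$, there is $m\in\mathcal N(x\beta)$ such that $\phi(u):=m^\top\nabla_vp(u,x\beta)\,xd$ is not identically zero.*

*Proof.* Let $\rho$ be the maximal dimension of $\mathcal V(v)$. Let $\mathcal Z$ be the set of regular $v$ such that $\mathcal V(\theta v)\subseteq\mathcal V(v)$ for every $\theta\in\mathbb R$.

*Step 1: $\mathcal Z$ is null.* Suppose not. Lemma 1, applied to the family $\{p(u,\theta v)\}_{u,\theta}$, then shows that $\mathcal Z$ contains every regular $v$. Choose a free $w\in\mathbb R^{T_0-1}$ such that $(w,s)$ is regular for almost every $s$. The relation (4) at $(w,s)$ then also holds at $\theta(w,s)$:

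$$F(u+\theta s)\sum_Sb_S(s)g_S^\theta(u)=\sum_Sa_S(s)g_S^\theta(u),\qquad g_S^\theta(u):=\prod_{t\in S}F(u+\theta w_t).$$

By meromorphy, this identity extends to complex $s$.

For almost every $\theta$, the vector $\theta w$ is free. There is then $u_\theta\in[0,1]$ at which the sum on the left is not identically zero in $s$. Thus $s\mapsto F(u_\theta+\theta s)$ is a ratio of two elements of the fixed finite-dimensional space $\operatorname{span}\{a_S,b_S\}$.

Multiply this space by a polynomial that removes its poles near the closed unit disc. By compactness and Hurwitz's theorem, its nonzero elements have at most $n_0$ zeros in that disc, for some finite $n_0$. For every $z\in\mathbb C$, the equation $F=z$ therefore has at most $n_0$ solutions within distance $|\theta|$ of $u_\theta$. Letting $\theta\to\infty$ shows that $F$ takes each finite value at most $n_0$ times on $\mathbb C$. By Picard's theorem, $F$ is rational. A bounded rational function on $\mathbb R$ has equal limits at $\pm\infty$, which is impossible for a distribution function.

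*Step 2: proof of (a).* First let $b=c\beta$ with $c>0$ and $c\ne1$. If the assertion fails, then $\mathcal V(v)\subseteq\mathcal V(cv)$ on a set of positive measure. By Lemma 1, $\dim\{\mathcal V(v)+\mathcal V(cv)\}\le\rho$ for every $v$. For almost every $v$, all the points $c^jv$ with $j\in\mathbb Z$ are regular, and hence $\mathcal V(c^jv)=\mathcal V(v)$. For $m\in\mathcal N(v)$, the analytic function $\theta\mapsto m^\top p(u,\theta v)$ then vanishes along a sequence tending to zero, so it vanishes identically. Thus almost every $v$ lies in $\mathcal Z$, contrary to Step 1.

If $b$ and $\beta$ are linearly independent, the map $x\mapsto(xb,x\beta)$ is onto $\mathbb R^{2T_0}$. For any $v'$, take a nonzero $m\in\mathcal N(v')$. The analytic function $v\mapsto m(F(v_1),\dots,F(v_{T_0}))$ is not identically zero, so it is nonzero almost everywhere. Fubini's theorem completes the proof of (a).

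*Step 3: proof of (b).* First let $d$ be a multiple of $\beta$. If the assertion fails, then on a set of positive measure we have $\nabla_vp(u,v)v\in\mathcal V(v)$ for all $u$. By Lemma 1, this holds at every regular $v$.

Fix a regular $v$. Choose $u_1,\dots,u_\rho$ so that the columns of $M(\theta):=[\,p(u_i,\theta v)\,]_{i\le\rho}$ form a basis of $\mathcal V(\theta v)$ for $\theta$ near one. Then $M'(\theta)=M(\theta)D(\theta)$ for a continuous matrix $D$. For $m\in\mathcal N(v)$, the row $m^\top M(\theta)$ solves a linear differential equation and vanishes at $\theta=1$. It therefore vanishes near one. Hence $m\in\mathcal N(\theta v)$ for $\theta$ near one, and for all $\theta$ by analyticity. Every regular $v$ thus lies in $\mathcal Z$, again contrary to Step 1.

Finally, let $d$ be linearly independent of $\beta$. By the case just proved, for almost every $v$ there is $m\in\mathcal N(v)$ for which the linear map $\delta\mapsto m^\top\nabla_vp(\cdot,v)\,\delta$ is nonzero. It is then nonzero at almost every $\delta$. Since $x\mapsto(x\beta,xd)$ is onto $\mathbb R^{2T_0}$, Fubini's theorem gives the assertion. ∎
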